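\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=30mm,top=25mm,right=30mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}

\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title{Invariant five-colorings of unimodular\\ random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every unimodular random planar graph has an invariant random proper coloring with five colors. Nothing is assumed about amenability, the expected degree or the number of ends. It follows that every locally finite planar graph has a random proper $5$-coloring whose law is invariant under all automorphisms.

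The usual induction on vertices of small degree is not available for non-amenable graphs. We turn it into a counting inequality for finite planar graphs, and combine that with a fixed point argument on trees.
\end{abstract}

\section{Introduction}\label{section:intro}

A finite planar graph can be colored with five colors by repeatedly removing a vertex of degree at most five. Compactness extends the conclusion to infinite planar graphs, but the resulting coloring ignores the symmetries of the graph. Nor can one imitate the finite proof in a symmetric way, since in a hyperbolic tiling all degrees may be as large as we like.

Our main result is that the five color theorem nevertheless has an invariant version.

\begin{theorem}\label{theorem:main}
Every unimodular random planar graph has an invariant random $5$-coloring.
\end{theorem}

\noindent
Graphs are simple and locally finite unless we say otherwise, and $[q]=\{1,\dots,q\}$. A unimodular random graph is a random connected rooted graph satisfying the mass transport principle, which is recalled in Section \ref{section:preliminaries}.

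\begin{definition}
An invariant random $q$-coloring of a unimodular random graph $\mu$ is a unimodular random graph with a proper vertex coloring by $[q]$, whose law becomes $\mu$ when the colors are forgotten.
\end{definition}

Symmetric colorings of planar graphs are the subject of two old questions, both recorded in \cite{timar11}. Lyons and Schramm asked whether a quasi-transitive graph $G$ has an invariant random coloring with $\chi(G)$ colors, which for planar graphs would mean at most four. Bowen and Lyons asked whether a quasi-transitive planar graph even has a periodic $4$-coloring, and noted that five colors suffice in the Euclidean case. Abrishami, Esperet, Giocanti, Hamann, Knappe and M\"oller \cite{abrishami} found planar examples with infinitely many ends and no periodic coloring at all. Waite \cite{waite} showed that periodic colorings do exist in the one-ended case, with five colors when the graph is Euclidean.

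For amenable unimodular planar graphs, four colors suffice by the four color theorem and a weak limit argument. There the research has concentrated on colorings that use no extra randomness \cite{angel,timar11}, and Hsu, Sium and Thornton \cite{hsu} recently obtained measurable $5$-colorings of hyperfinite Borel planar measure preserving graphs. Without amenability one has the general bounds in terms of the maximum degree \cite{kst,cmt}. We know of no absolute bound for planar graphs in the literature. Theorem \ref{theorem:main} shows that there is one, and that its optimal value is four or five. We do not decide between these two values.

\medskip

Our strategy is taken from T\'oth's construction of invariant Schreier decorations \cite{toth}. He does not try to decorate a given graphing measurably, but allows additional randomness. The tree-like part of the problem is then solved by a random rule that spreads outwards from a root, and whose law does not depend on that root. Errors of small measure are removed at the end by a weak limit.

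For balanced orientations the rule on trees can be written down explicitly. For colorings we have to work on a tree decomposition, and it is not clear that any root-independent rule exists. We obtain one from Brouwer's theorem. To keep the fixed point from degenerating we need the following finite statement, in which $P_q(F)$ is the number of proper $q$-colorings of $F$, and $P_q(\emptyset)=1$.

\begin{theorem}\label{theorem:counting}
If $v$ is a vertex of degree at most $d$ in a finite planar graph $F$, then
\[P_5(F)\ \geq\ 5^{-d^2}P_5(F-v).\]
\end{theorem}

The point is that the constant does not depend on $F$. We call a graphing \emph{$q$-robust} if there is a $c>0$ such that $P_q(F)\geq cP_q(F-v)$ for all its finite subgraphs $F$ and all $v\in V(F)$. Our second ingredient does not mention planarity.

\begin{theorem}\label{theorem:treeable}
The unimodular random graph represented by a treeable $q$-robust graphing has an invariant random $q$-coloring.
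\end{theorem}

\noindent
Theorem \ref{theorem:main} follows from these two results by approximating a planar graphing with treeable planar covers. The covers are provided by Ishikura \cite{ishikura}, who constructed them to prove soficity.

\medskip

We derive three corollaries. The first assumes neither unimodularity nor any transitivity, so it also covers the examples of \cite{abrishami}.

\begin{corollary}\label{corollary:all}
Every locally finite planar graph $G$ has a random proper $5$-coloring with $\Aut(G)$-invariant law.
\end{corollary}

A graphing $\G$ is a \emph{local isomorphic image} of $\G'$ if some measure preserving map sends almost every component of $\G'$ isomorphically onto a component of $\G$.

\begin{corollary}\label{corollary:graphing}
Every graphing with planar components is a local isomorphic image of a graphing that has a measurable proper $5$-coloring.
\end{corollary}

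\begin{corollary}\label{corollary:minor}
The unimodular random graph represented by a treeable graphing with no $K_t$ minor has an invariant random coloring with $O(t\sqrt{\log t})$ colors, whatever the degree bound is.
\end{corollary}

\begin{remark}
Changing the graphing in Corollary \ref{corollary:graphing} is necessary. Already on the $d$-regular tree, the number of colors needed by a factor of i.i.d.\ coloring tends to infinity with $d$, see \cite[Section 5]{lyonsnazarov}.
\end{remark}

The number five enters the proof of Theorem \ref{theorem:main} only through Theorem \ref{theorem:counting}. A positive answer to the second part of the next question would therefore settle the first.

\begin{question}
Does Theorem \ref{theorem:main} hold with four colors? Is $P_4(F)/P_4(F-v)$ bounded away from zero on planar graphs of bounded degree?
\end{question}

Section \ref{section:preliminaries} collects the background. We prove Theorem \ref{theorem:counting} in Section \ref{section:counting} and Theorem \ref{theorem:treeable} in Section \ref{section:trees}. Section \ref{section:main} contains the proof of Theorem \ref{theorem:main}, and Section \ref{section:corollaries} those of the corollaries.

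\section{Unimodularity, graphings and tree decompositions}\label{section:preliminaries}

Our general references are \cite{aldouslyons} and \cite[Chapter 18]{lovasz}.

\subsection{Unimodular networks}

A \emph{network} is a connected graph with marks from a Polish space on its vertices and directed edges. Two rooted networks are close if large balls around their roots are isomorphic, with corresponding marks close. A random rooted network $(G,o)$ is \emph{unimodular} if
\[\mathbb{E}\sum_{x\in V(G)} f(G,o,x)=\mathbb{E}\sum_{x\in V(G)} f(G,x,o)\]
for every nonnegative Borel function $f$ of isomorphism classes of birooted networks. We use the following standard facts.
\begin{enumerate}[(U1)]
\item Finite networks with a uniform root are unimodular, and so are weak limits of unimodular networks.
\item Unimodularity is preserved by adding random marks whose law depends measurably and equivariantly on the network, and does not depend on the root.
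\item It is preserved by passing to the component of the root in a subgraph determined by the unrooted network, and by conditioning on an event that does not depend on the root.
\item A property that holds almost surely at the root holds almost surely at every vertex.
\end{enumerate}

\begin{lemma}\label{lemma:limit}
If the unimodular random graphs $\mu_n$ have invariant random $q$-colorings and converge weakly to $\mu$, then $\mu$ has one as well.
\end{lemma}

\begin{proof}
Forgetting the colors is a continuous map under which compact sets have compact preimages. Hence the colored versions of the $\mu_n$ form a tight sequence. A subsequential limit projects to $\mu$ and is unimodular by (U1). It is properly colored, as this is a closed condition.
\end{proof}

We also need the soficity of marked trees.

\begin{theorem}[\cite{bls}, see also \cite{bowen,eleklippner}]\label{theorem:sofic}
Every unimodular random network whose underlying graph is a tree is a weak limit of uniformly rooted finite networks with the same mark space.
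\end{theorem}

\noindent
If the finite networks are disconnected, one keeps the component of the root.

\subsection{Graphings}

A locally countable Borel graph on a standard probability space $(X,\nu)$ is \emph{measure preserving} if $\nu$ is preserved by all Borel partial bijections that move points along edges. A \emph{graphing} is a measure preserving graph $\G$ of bounded degree. The component of a $\nu$-random point is a unimodular random graph $\mu_{\G}$, and we say that $\G$ \emph{represents} it. Conversely, every unimodular network of bounded degree is represented by a graphing with Borel marks. Null sets of components will be ignored.

We call $\G$ \emph{treeable} if there is an acyclic measure preserving graph $\T$ on $X$, not necessarily locally finite, such that every component of $\G$ lies in a component of $\T$. One usually asks for the components to be equal. Our form of the definition makes it evident that treeability passes to Borel subgraphs.

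\subsection{Coloring outwards along a tree}

Let $T$ be a countable tree and let $(B_t)_{t\in V(T)}$ be subsets covering a countable set $V$, called \emph{bags}. Assume that for each $x\in V$ the set $\{t : x\in B_t\}$ spans a subtree, and that $S_{st}=B_s\cap B_t$ is finite for every edge $st$ of $T$. Probability measures $\lambda_t$ on $[q]^{B_t}$ are \emph{consistent} if $\lambda_s$ and $\lambda_t$ have the same marginal on $S_{st}$ for every edge $st$.

Given consistent measures and a root $r\in V(T)$, we color $B_r$ according to $\lambda_r$ and move away from $r$. When we step from $s$ to $t$, the colored part of $B_t$ is exactly $S_{st}$. We color the rest according to $\lambda_t$ conditioned on these colors, with fresh randomness. The next lemma plays the role of the root-independence of the random tree orientation in \cite[Section 3.1]{toth}.

\begin{lemma}\label{lemma:gluing}
The restriction of the resulting coloring to $B_t$ has law $\lambda_t$ for every $t$. The law of the whole coloring does not depend on $r$.
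\end{lemma}

\begin{proof}
The first claim follows from consistency by induction on the distance from $r$. This also shows that almost surely we only condition on events of positive probability.

For the second claim it suffices to compare adjacent roots $s$ and $t$. Both procedures have the following description. Color $S_{st}$ according to the common marginal, extend to $B_s$ and to $B_t$ conditionally independently, and continue away from the edge $st$.
\end{proof}

\section{Counting colorings of finite graphs}\label{section:counting}

Here we prove Theorem \ref{theorem:counting}. Expanding the chromatic polynomial at a vertex of small degree with nonnegative coefficients goes back to Birkhoff and Lewis \cite{birkhofflewis}, and to Oxley \cite{oxley} for minor-closed classes. We apply such an expansion to $F$ and to $F-v$ at the same time.

Call a pair $(F,v)$ \emph{$q$-reduced} if every vertex other than $v$ and its neighbors has degree at least $q+1$.

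\begin{lemma}\label{lemma:reduction}
Let $\mathcal{C}$ be a minor-closed class of finite graphs, and let $c>0$. Consider the pairs $(F,v)$ with $F\in\mathcal{C}$ and $\deg v\leq d$. If $P_q(F)\geq cP_q(F-v)$ holds for the $q$-reduced pairs, then it holds for all of them.
\end{lemma}

\begin{proof}
We use induction on $|V(F)|$. If $(F,v)$ is not reduced, pick a vertex $u\neq v$ that is not adjacent to $v$ and has degree $k\leq q$. Let $u_1,\dots,u_k$ be its neighbors. A proper coloring $\varphi$ of $F-u$ has $q-|\{\varphi(u_1),\dots,\varphi(u_k)\}|$ extensions to $u$. Matching each repeated color with its first occurrence, we can write this number as
\[(q-k)+\sum_{j<i}\mathbf{1}\big[\varphi(u_i)=\varphi(u_j),\ \text{and }\varphi(u_j)\neq\varphi(u_l)\text{ for all }l<j\big].\]
The term of $j<i$ vanishes if $u_i$ and $u_j$ are adjacent. Otherwise let $F_{ij}$ be the simple graph obtained from $F-u$ by identifying $u_i$ with $u_j$ and joining the new vertex to $u_1,\dots,u_{j-1}$. It is a minor of $F$, as we see by contracting $uu_i$ and $uu_j$. Summing over $\varphi$ gives
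\[P_q(F)=(q-k)P_q(F-u)+\sum P_q(F_{ij}).\]
Since $v$ is none of $u,u_1,\dots,u_k$, the same computation in $F-v$ gives
\[P_q(F-v)=(q-k)P_q(F-u-v)+\sum P_q(F_{ij}-v),\]
with the sum over the same pairs. The graphs $F-u$ and $F_{ij}$ are smaller members of $\mathcal{C}$, and $v$ has degree at most $d$ in each. All coefficients are nonnegative, so we can apply the induction hypothesis term by term.
\end{proof}

\begin{lemma}\label{lemma:small}
If $F$ is planar, $(F,v)$ is $5$-reduced and $\deg v\leq d$, then $|V(F)|\leq d^2+1$.
\end{lemma}

\begin{proof}
A component not containing $v$ would have minimum degree at least $6$, so $F$ is connected. Let $L_i$ be the set of vertices at distance $i$ from $v$, and put $n_i=|L_i|$. Fix $i\geq1$ with $n_{i+1}>0$. Let $W=\bigcup_{j>i}L_j$ and $w=|W|$. Write $a$ for the number of edges inside $W$, and $b$ for the number of edges between $W$ and $L_i$. All degrees in $W$ are at least $6$, so
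\begin{equation}\label{eqn:degrees}
6w\leq 2a+b.
\end{equation}

Contracting the ball of radius $i$ around $v$ and merging parallel edges leaves a planar graph with $w+1$ vertices and $a+n_{i+1}$ edges. A planar graph on $n\geq2$ vertices has at most $3n-5$ edges, hence
\begin{equation}\label{eqn:outer}
a+n_{i+1}\leq 3w-2.
\end{equation}

Now contract only the ball of radius $i-1$, to a vertex $z$, merge parallel edges, and delete the edges inside $L_i$. The neighbors of $z$ are the vertices of $L_i$. We can add a path through them, in their order around $z$, without losing planarity. The resulting simple graph has $w+n_i+1\geq3$ vertices and $a+b+2n_i-1$ edges. The bound $3n-6$ gives
\begin{equation}\label{eqn:inner}
a+b\leq 3w+n_i-2.
\end{equation}
Adding (\ref{eqn:outer}) and (\ref{eqn:inner}) and comparing with (\ref{eqn:degrees}), we get $n_{i+1}\leq n_i-4$. As $n_1\leq d$, there are at most $d$ nonempty sets $L_i$ with $i\geq 1$, each of size at most $d$.
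\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:counting}]
By Lemma \ref{lemma:reduction} we may assume that $(F,v)$ is $5$-reduced. Then $P_5(F-v)\leq5^{d^2}$ by Lemma \ref{lemma:small}, while $P_5(F)\geq1$ by the five color theorem.
\end{proof}

\section{Invariant colorings of treeable graphings}\label{section:trees}

We turn to Theorem \ref{theorem:treeable}. Let $\G$ be a treeable graphing on $(X,\nu)$ that is $q$-robust with constant $c\leq1$, and let $\T$ be as in the definition of treeability.

\subsection{Bags}

By the Feldman--Moore theorem $\T$ is a union of countably many Borel matchings. Let $\T_L$ be the union of the first $L$ of them. Let $\G_L$ consist of those edges of $\G$ whose endpoints are at distance at most $L$ in $\T_L$. The graphings $\G_L$ increase to $\G$, so $\mu_{\G_L}\to\mu_{\G}$. By Lemma \ref{lemma:limit} it is enough to color $\mu_{\G_L}$ for a fixed $L\geq1$.

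Let $T$ be a component of $\T_L$, and let $H$ be the restriction of $\G_L$ to $V(T)$. For a finite set $U\subseteq V(T)$ we abbreviate $P_q(H[U])$ to $P(U)$. The notation $s\sim t$ refers to adjacency in $T$.

The bag $B_t$ is the ball of radius $L$ around $t$ in $T$. The degrees of $T$ are at most $L$, so all bags have size at most some $b=b(L)$. The bags containing $x$ are those indexed by the subtree $B_x$, and an edge $xy$ of $H$ lies inside $B_x$. For $s\sim t$ put $S_{st}=B_s\cap B_t$, and let $V_{s\to t}$ be the set of vertices outside $B_t$ that are closer to $s$ than to $t$. These sets have the following properties.
\begin{enumerate}[(B1)]
\item The sets $V_{s\to t}$, $s\sim t$, partition $V(T)\setminus B_t$.
\item Every $H$-neighbor of a vertex of $V_{s\to t}$ lies in $V_{s\to t}\cup S_{st}$.
\item For $u\sim t$, the set $V_{t\to u}$ is the union of $B_t\setminus S_{tu}$ and the sets $V_{s\to t}$ with $s\neq u$.
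\end{enumerate}
The first is clear. For (B2), a path of length at most $L$ starting in $V_{s\to t}$ cannot reach $t$. Its endpoint is therefore closer to $s$ than to $t$, so it lies in $B_s$ if it lies in $B_t$. For (B3), the set $V_{t\to u}$ consists of the vertices on the side of $t$ whose distance from $t$ is at least $L$, and $B_t\setminus S_{tu}$ consists of those for which it is exactly $L$.

\subsection{Messages}

We look for consistent measures on the bags in a product form, familiar from Markov chains on trees \cite{zachary} and from belief propagation. A \emph{message} $m_{s\to t}$ is a probability vector on $[q]^{S_{st}}$. For a family $m$ of messages, an edge $tu$ of $T$ and $\sigma\in[q]^{S_{tu}}$, set
\begin{equation}\label{eqn:update}
f_{t\to u}(m)(\sigma)=\sum_{\tau:\ \tau|_{S_{tu}}=\sigma}\ \prod_{s\sim t,\ s\neq u}m_{s\to t}(\tau|_{S_{st}}),
\qquad
Z_t(m)=\sum_{\tau}\prod_{s\sim t}m_{s\to t}(\tau|_{S_{st}}).
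\end{equation}
In both sums $\tau$ runs over proper $q$-colorings of $H[B_t]$. Note that
\begin{equation}\label{eqn:pairing}
Z_t(m)=\sum_\sigma f_{t\to u}(m)(\sigma)\,m_{u\to t}(\sigma)\leq\|f_{t\to u}(m)\|_1.
\end{equation}

For arbitrary messages $Z_t(m)$ can vanish, so we only allow messages that come from finite pieces of $H$. For a finite set $U\subseteq V_{s\to t}$, let $p_{s\to t}^U$ be the law of the restriction to $S_{st}$ of a uniform proper $q$-coloring of $H[U\cup S_{st}]$. Such colorings exist by robustness. Let $K_{s\to t}$ be the closed convex hull of all the $p_{s\to t}^U$. Cones of coloring counts of a similar kind were studied by Dvo\v{r}\'ak and Lidick\'y \cite{dvoraklidicky} in connection with the four color theorem.

\begin{lemma}\label{lemma:positive}
Put $\delta=c^bq^{-bL}$. If $m_{s\to t}\in K_{s\to t}$ for all $s\sim t$, then $Z_t(m)\geq\delta$, and for every $u\sim t$
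\[\frac{f_{t\to u}(m)}{\|f_{t\to u}(m)\|_1}\in K_{t\to u}.\]
\end{lemma}

\begin{proof}
Suppose first that $m_{s\to t}=p_{s\to t}^{U_s}$ for all $s\sim t$. By (B1) and (B2), the sets $U_s$ are disjoint, there are no edges between them, and the neighbors of $U_s$ in $B_t$ lie in $S_{st}$. Counting colorings according to their restriction to $B_t$, we get
\[Z_t(m)=\frac{P\big(B_t\cup\bigcup_s U_s\big)}{\prod_s P(U_s\cup S_{st})}.\]
Remove the vertices of $B_t$ one by one. Robustness shows that the numerator is at least $c^b\prod_sP(U_s)$. There are at most $L$ factors in the denominator, and $P(U_s\cup S_{st})\leq q^bP(U_s)$. Thus $Z_t(m)\geq\delta$.

The same count shows that $f_{t\to u}(m)$ is a positive multiple of $p_{t\to u}^U$, where
\[U=(B_t\setminus S_{tu})\cup\bigcup_{s\neq u}U_s.\]
This is a finite subset of $V_{t\to u}$ by (B3).

Both expressions in (\ref{eqn:update}) are linear in each message that occurs in them. So if the messages are convex combinations of vectors $p_{s\to t}^{U_s}$, then still $Z_t(m)\geq\delta$, and $f_{t\to u}(m)$ is a nonnegative combination of vectors $p_{t\to u}^U$. Its normalization then lies in $K_{t\to u}$. By (\ref{eqn:pairing}) the normalizing constant is at least $\delta$, so both claims pass to the closures by continuity.
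\end{proof}

We say that $m$ is \emph{stable} if for every directed edge $(t,u)$ of $T$ we have
\[m_{t\to u}\in K_{t\to u}\qquad\text{and}\qquad m_{t\to u}=\frac{f_{t\to u}(m)}{\|f_{t\to u}(m)\|_1}.\]

\subsection{An invariant fixed point}

Fix a Borel injection $\ell:X\to[0,1]$, and let $(T,o,\ell)$ be the labeled $\T_L$-component of a $\nu$-random point. The labels identify the vertices as points of $X$. In particular they determine $H$ and all the objects defined above.

\begin{proposition}\label{proposition:fixed}
One can add a random stable family of messages $m$ to $(T,o,\ell)$ so that $(T,o,\ell,m)$ is unimodular.
\end{proposition}

\begin{proof}
We first record the relevant data in marks. Using the order of the labels, identify each $B_t$ with $[|B_t|]$ and each $[q]^{S_{st}}$ with $[q]^{|S_{st}|}$. Mark the vertex $t$ by $\ell(t)$ and by the graph $H[B_t]$, viewed as a graph on $[|B_t|]$. Mark the directed edge $(s,t)$ by the subset of $[|B_t|]$ corresponding to $S_{st}$, and by $K_{s\to t}$.

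Thus an edge mark is a pair $(S,K)$, where $S\subseteq[b]$ and $K$ is a nonempty compact convex set of probability vectors on $[q]^{|S|}$. With the Hausdorff metric on the second coordinate, the mark spaces are compact. The marks are Borel, because $K_{s\to t}$ is the Hausdorff limit of the polytopes obtained from the sets $U$ within distance $n$ of $t$. By Theorem \ref{theorem:sofic} the marked tree is the weak limit of some finite networks $N_n$.

Let $N$ be any network with such marks, and consider the families $m$ that choose for each directed edge a point of the set $K$ marked on it. Call $(t,u)$ \emph{regular} if the subsets marked on the edges $(s,t)$ are all contained in the vertex set of the graph marked at $t$, and the subsets marked on $(t,u)$ and $(u,t)$ have equal size. For a regular edge, formula (\ref{eqn:update}) defines $f_{t\to u}(m)$ in terms of the marks. Let $\Psi(m)_{t\to u}$ be the point of $K_{t\to u}$ nearest, in the Euclidean norm, to
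\[\frac{f_{t\to u}(m)}{\max\{\|f_{t\to u}(m)\|_1,\delta\}}.\]
For the other edges put $\Psi(m)_{t\to u}=m_{t\to u}$.

Regularity depends only on the discrete part of the marks. The nearest point of a compact convex set depends continuously on the set and on the point being projected. Hence $\Psi(m)_{t\to u}$ is a continuous function of the marks and messages around $t$.

On $N_n$, the map $\Psi$ is a continuous self-map of a finite product of compact convex sets. By Brouwer's theorem it has a fixed point, which we add to $N_n$ as further marks. Messages range over a compact space, so along a subsequence these networks converge weakly. The limit is unimodular, and it is our marked tree together with a random family $m$.

The conditions $m_{t\to u}\in K_{t\to u}$ and $\Psi(m)_{t\to u}=m_{t\to u}$ on the edges leaving the root are closed. So they hold almost surely in the limit, and by (U4) they hold on all edges. Every edge of $T$ is regular. By Lemma \ref{lemma:positive} and (\ref{eqn:pairing}), neither the maximum nor the projection in the definition of $\Psi$ has any effect there. Therefore $m$ is stable.
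\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:treeable}]
Take $m$ from Proposition \ref{proposition:fixed}. Since $Z_t(m)>0$, the formula
\[\lambda_t(\tau)=\frac{1}{Z_t(m)}\prod_{s\sim t}m_{s\to t}(\tau|_{S_{st}})\]
defines a probability measure on the proper colorings of $H[B_t]$. Its marginal on $S_{tu}$ is proportional to $f_{t\to u}(m)(\sigma)\,m_{u\to t}(\sigma)$. By stability it is proportional to
\[m_{t\to u}(\sigma)\,m_{u\to t}(\sigma).\]
This expression is symmetric in $t$ and $u$, so the measures $\lambda_t$ are consistent.

Color $V(T)$ as in Lemma \ref{lemma:gluing}. Each edge of $H$ lies in a bag, so we get a proper coloring of $H$. Given $(T,\ell,m)$, its law does not depend on the root, so the colored network is unimodular by (U2). By (U3) the colored $H$-component of the root is an invariant random $q$-coloring of $\mu_{\G_L}$, as required.
\end{proof}

\section{Proof of the main theorem}\label{section:main}

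By Theorem \ref{theorem:counting}, every graphing with planar components is $5$-robust. If the components are one-ended, or more generally accessible, then the graphing is also treeable \cite{cgmt,jardon}, and Theorem \ref{theorem:treeable} applies directly. For the general case we quote two results.

A \emph{planar rotation system} of a graph is the family of cyclic orders of the edges around the vertices in some drawing in the plane.

\begin{theorem}[Tim\'ar \cite{timar23}]\label{theorem:timar}
A unimodular random planar graph of finite expected degree can be marked with a random planar rotation system so that the resulting network is unimodular.
\end{theorem}

A Borel simplicial complex is called measure preserving, or treeable, if its $1$-skeleton is.

\begin{theorem}[Ishikura {\cite[Theorem 1.5]{ishikura}}]\label{theorem:ishikura}
Let $\Sigma$ be a measure preserving complex of bounded degree on a probability space $Y$, whose components are triangulated planar surfaces with boundary. There are treeable measure preserving complexes $\Sigma_n$ with planar components on probability spaces $Y_n$, and measure preserving maps $\pi_n:Y_n\to Y$, with the following properties.
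\begin{enumerate}[i)]
\item On almost every component, $\pi_n$ is a simplicial covering of a component of $\Sigma$.
\item Let $\psi^1,\dots,\psi^k$ be Borel partial bijections of $Y$ moving points along edges of $\Sigma$, and let $\psi^1_n,\dots,\psi^k_n$ be their lifts along $\pi_n$. Then the measure of the set of fixed points of $\psi_n^1\cdots\psi_n^k$ tends to that of $\psi^1\cdots\psi^k$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Let $\mu$ be a unimodular random planar graph. Delete all edges at vertices of degree larger than $\Delta$, and keep the component of the root. The result is unimodular and tends to $\mu$ as $\Delta\to\infty$. By Lemma \ref{lemma:limit} we may therefore assume that the degrees are bounded. A finite graph can be given a uniform random proper $5$-coloring, so by (U2) and (U3) we may also assume that the graph is almost surely infinite.

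Using Theorem \ref{theorem:timar}, represent $\mu$ by a graphing $\G$ on $(X,\nu)$ with a Borel planar rotation system. We thicken $\G$ to a surface. For a directed edge $e=(x,y)$, let $e^+=(y,z)$ be the next directed edge along its face, so that $yz$ follows $yx$ in the cyclic order at $y$. Let $Y$ be the disjoint union of $X$ and the set of directed edges. Let $\Sigma$ be the complex on $Y$ generated by the triangles
\[\{x,y,e\}\quad\text{and}\quad\{y,e,e^+\},\qquad e=(x,y).\]
The components of $\G$ are infinite and simple, so each facial walk is infinite or has length at least $3$. Thus we have attached a triangulated collar along each facial walk. The link of a point of $X$ is a cycle, and the link of a directed edge is a path. Each component of $\Sigma$ is the ribbon surface of a planar rotation system, and so it is a planar surface with boundary.

Give a set of directed edges the $\nu$-integral of its outdegree as measure, and normalize the total measure of $Y$ to $1$. Then $\Sigma$ is measure preserving and has bounded degree, so Theorem \ref{theorem:ishikura} applies.

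Let $\G^+$ be the graphing on $Y$ with the same edges as $\G$, the points of $Y\setminus X$ being isolated. Let $\G_n$ be the graphing on $Y_n$ formed by the edges of $\Sigma_n$ that project to edges of $\G$. It is treeable and has planar components. By Theorems \ref{theorem:counting} and \ref{theorem:treeable}, $\mu_{\G_n}$ has an invariant random $5$-coloring.

We claim that $\mu_{\G_n}\to\mu_{\G^+}$. Split the edges of $\G$ into finitely many Borel matchings, viewed as partial involutions, and fix $r$. For each word of length at most $2r+1$ in these involutions, the fixed set of the lifted word is contained in the $\pi_n$-preimage of the fixed set of the word. By ii) the measure of the difference tends to $0$. There are finitely many such words. So for a random $y\in Y_n$, with probability tending to $1$, every closed walk of length at most $2r+1$ from $\pi_n(y)$ in $\G^+$ lifts to a closed walk from $y$. In that case $\pi_n$ is an isomorphism between the balls of radius $r$, which proves the claim.

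By Lemma \ref{lemma:limit}, $\mu_{\G^+}$ has an invariant random $5$-coloring. Conditioning on the graph having more than one vertex gives one of $\mu$.
\end{proof}

\section{Automorphisms, graphings and minors}\label{section:corollaries}

\subsection{Arbitrary planar graphs}

Call a connected graph \emph{good} if it has a random proper $5$-coloring with automorphism-invariant law. After applying a uniform random permutation of the colors, we may assume that the law is invariant under these permutations too. Fix one such law for each isomorphism class of good graphs. It transfers unambiguously to every graph in the class, and we call it the \emph{chosen law}. Its marginal on a vertex is uniform on $[5]$, and its marginal on an edge is uniform on the $20$ ordered pairs of distinct colors.

\begin{lemma}\label{lemma:cocompact}
Let $G$ be a connected planar graph on which a group $\Gamma$ acts with finitely many orbits and finite vertex stabilizers. Then $G$ is good.
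\end{lemma}

\begin{proof}
Choose the root among orbit representatives $x$ with probabilities proportional to $1/|\Gamma_x|$. This makes $G$ unimodular, see \cite[Section 3]{aldouslyons}. Color it by Theorem \ref{theorem:main}, and add independent uniform labels $\ell$ from $[0,1]$ to the vertices.

The labeled graph almost surely has no nontrivial automorphism. Hence the conditional law of the coloring given the rooted labeled graph defines a measure $\lambda(\ell,x)$ on proper colorings of $G$, for every vertex $x$ and almost every labeling $\ell$ of $G$. It satisfies $\lambda(g\ell,gx)=g\lambda(\ell,x)$ for $g\in\Aut(G)$.

By the mass transport principle, the measure on colored labeled graphs with two adjacent roots is invariant under swapping the roots. Uniqueness of disintegration gives $\lambda(\ell,x)=\lambda(\ell,y)$ almost surely for adjacent $x$ and $y$, and so for all $x$ and $y$. Therefore the average of $\lambda(\ell,x)$ over $\ell$ is $\Aut(G)$-invariant.
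\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:all}]
Suppose first that $G$ is $3$-connected. Its planar rotation system is unique up to reversal \cite{imrich}. An automorphism that preserves the rotation system and fixes a directed edge is the identity, so the vertex stabilizers of $\Aut(G)$ are finite. Enumerate the orbits, and let $A_n$ be the union of the first $n$. The stabilizer of a component of $G[A_n]$ acts on that component with at most $n$ orbits. So the components are good by Lemma \ref{lemma:cocompact}. Color them independently with their chosen laws, and give color $1$ to the vertices outside $A_n$. This is an $\Aut(G)$-invariant measure on the compact space $[5]^{V(G)}$. A subsequential weak limit shows that $G$ is good.

Next let $G$ be $2$-connected. We use its Tutte decomposition, which exists for locally finite graphs by \cite{dss}. This is an $\Aut(G)$-invariant tree decomposition in which adjacent bags share two vertices. The \emph{torso} of a bag is the graph it induces, with each such shared pair joined by an edge. Every torso is $3$-connected, a finite cycle or a single edge. The added edges can be replaced by internally disjoint paths of $G$ outside the bag, so the torsos are planar and locally finite. Hence they are good. Their chosen laws are consistent, since the marginal on an edge is always the same. Lemma \ref{lemma:gluing} produces a random proper coloring of $G$. An automorphism only changes the root of this construction, so the law is invariant.

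For connected $G$ we argue in the same way with the tree of blocks and cut vertices, where adjacent bags share a single vertex. Finally, different components are colored independently with their chosen laws.
\end{proof}

\subsection{Graphings and excluded minors}

\begin{proof}[Proof of Corollary \ref{corollary:graphing}]
We use the following correspondence from \cite[Section 6.1]{toth}. Suppose that all bounded degree unimodular random graphs with a property $P$ have a unimodular decoration with a property $Q$. Then every graphing whose components have $P$ is a local isomorphic image of a graphing with a measurable decoration that has $Q$. By Theorem \ref{theorem:main} this applies when $P$ is planarity and $Q$ says that the decoration is a proper $5$-coloring.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:minor}]
By the theorem of Kostochka \cite{kostochka} and Thomason \cite{thomason}, there is an integer $q=O(t\sqrt{\log t})$ such that all finite graphs with no $K_t$ minor have average degree less than $q$. In particular they are $q$-colorable. Let $F$ be such a graph on $n$ vertices, with $(F,v)$ a $q$-reduced pair and $\deg v\leq d$. Summing the degrees gives $(q+1)(n-d-1)<qn$, that is, $n<(q+1)(d+1)$. So the hypothesis of Lemma \ref{lemma:reduction} holds with $c=q^{-(q+1)(d+1)}$. Every graphing with no $K_t$ minor is therefore $q$-robust, and Theorem \ref{theorem:treeable} applies.
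\end{proof}

\end{document}
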